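# Proof of the Gebhard–Ruckenstein conjecture and of the Mott transition in the 1/r Hubbard chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1992 Gebhard and Ruckenstein conjectured the complete spectrum of the Hubbard chain with 1/r hopping. We prove the conjecture for every length, filling and interaction strength. We prove it in operator form: one unitary map, independent of the couplings, reduces both the kinetic energy and the double occupancy to independent two-level systems. It follows that the half-filled chain has charge gap max(U−W, 0), where W is the bandwidth. The central step is a common-modulus lemma, reminiscent of the prismatic limit of the Zamolodchikov model.

## 1. Introduction

Let $L\ge2$, $z_j=e^{2\pi i j/L}$ and $\theta_{jk}=z_j/(z_j-z_k)$. On the Fock space $\mathcal F$ of spin-½ fermions on $L$ sites, consider
$$H=\Delta\,T+UD,\qquad T=\sum_{j\ne k,\ \sigma}\theta_{jk}c^\dagger_{j\sigma}c_{k\sigma},\qquad D=\sum_j n_{j\uparrow}n_{j\downarrow},\qquad \Delta=\frac WL ,$$
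with $W>0$. A rephasing of the $c_{j\sigma}$ turns the hopping into $-i(-1)^{j-k}W/\big(2L\sin\frac{\pi(j-k)}L\big)$. So $H$ is the 1/r Hubbard chain [1], the itinerant parent of the Haldane–Shastry chain. The matrix $(\theta_{jk})$, with zero diagonal, is diagonalised by plane waves. Its eigenvalues form the set
$$\Lambda=\{-\tfrac{L-1}2,\ -\tfrac{L-3}2,\ \dots,\ \tfrac{L-1}2\}.$$

### Previous results

Gebhard and Ruckenstein guessed the spectrum from small systems and limiting cases, and deduced from it a Mott transition at $U=W$ [1, 2]. The best results towards their conjecture are the following.

- At $U=\infty$, Wang, Zhong and Coleman obtained the spectrum [3], and Wang and Gruber obtained commuting charges [4].
- At finite $U$, Göhmann and Inozemtsev found a Yangian symmetry [5]. Inozemtsev and Sasaki found additional scalar conserved currents and two-electron eigenfunctions [6].
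- Gebhard and Legeza confirmed the predicted ground-state energies numerically up to $L=128$ [7].

The lack of a proof is recorded in [8, §6], and to my knowledge the conjecture has remained open at finite $U$. A stronger operator form is assumed in variational and quench calculations [9, 10].

### New results

Regard $\Lambda$ as a path and label its edges by their midpoints $\kappa$. Put
$$\gamma(\kappa)=L^2/4-\kappa^2 .$$
A *word* is a map $\omega:\Lambda\to\{\uparrow,\downarrow,\bullet,\circ\}$, read from left to right. Words form an orthonormal basis of $(\mathbb C^4)^{\otimes\Lambda}$.

**Theorem 1.** There is a unitary map $\mathcal F\to(\mathbb C^4)^{\otimes\Lambda}$ under which $D=\#\bullet$, $N_\sigma=\#\sigma+\#\bullet$, and
$$T=\sum_{m\in\Lambda}m\,\mathbf 1[\omega_m\in\{\uparrow,\downarrow\}]+\sum_\kappa\sqrt{\gamma(\kappa)}\,\Big(|{\uparrow\downarrow}\rangle\langle{\bullet\circ}|+|{\bullet\circ}\rangle\langle{\uparrow\downarrow}|\Big)_{\kappa-\frac12,\,\kappa+\frac12}.$$

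Occurrences of $\uparrow\downarrow$ and $\bullet\circ$ cannot overlap, and exchanging one for the other creates no new occurrence. Each occurrence is therefore an independent two-level system, with Hamiltonian
$$\begin{pmatrix}2\Delta\kappa&\Delta\sqrt{\gamma(\kappa)}\\ \Delta\sqrt{\gamma(\kappa)}&U\end{pmatrix}.$$
Put
$$J(\varepsilon)=\tfrac12\Big(2\varepsilon-U+\sqrt{W^2+U^2-4U\varepsilon}\Big).$$
The two levels are $2\Delta\kappa-J(\Delta\kappa)$ and $U+J(\Delta\kappa)$. This gives:

**Corollary 2 (the Gebhard–Ruckenstein conjecture).** For every real $U$, the eigenvalues of $H$, with multiplicity, are
$$E(\omega)=\Delta\!\!\sum_{m:\ \omega_m\in\{\uparrow,\downarrow\}}\!\!m\;+\;U\,\#\!\bullet\;+\sum_{\bullet\circ\text{ at }\kappa}J(\Delta\kappa)-\sum_{\uparrow\downarrow\text{ at }\kappa}J(\Delta\kappa).$$

Since $\sum_{m\in\Lambda}m=0$, this is the effective Hamiltonian of [1], reproduced in [7, Eq. (30)].

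Let $E_0(N)$ be the ground-state energy with $N$ electrons.

**Corollary 3 (Mott transition).** For $U\ge0$, as $L\to\infty$ through even values,
$$E_0(L+1)+E_0(L-1)-2E_0(L)\longrightarrow\max(U-W,0).$$

Section 7 also gives ground states, commuting charges and the free energy.

### The idea

Bazhanov, Mangazeev, Okada and Sergeev [11] attach an elliptic modulus $(1-\sin\phi)/(1+\sin\phi)$ to each vertex of the Zamolodchikov model. Here $\phi$ is the inclination of one distinguished edge to the opposite face. Different vertices have different moduli in general. One linear constraint turns the tetrahedron into a prism and forces a common modulus.

A similar rigidity holds here. Consider a two-level block in which $D$ has splitting $1$ and the kinetic energy has splitting $W_b$. Let $2\psi$ be the angle between their Bloch vectors. For $U\geq 0$ the splitting of $H$ is
$$(W_b+U)\sqrt{1-\cos^2\phi\,\sin^2\psi},\qquad \sin\phi=\frac{|W_b-U|}{W_b+U}.$$
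This is the area of a lateral face, over a unit base edge, of a prism whose lateral edges have length $W_b+U$ and inclination $\phi$. The modulus of [11] equals $\min(U/W_b,\,W_b/U)$.

One linear constraint, conservation of momentum modulo $L$, forces $W_b=W$ in every block. All blocks then lie on one prism, whose height is $|U-W|$. This fixes the unknown off-diagonal matrix elements. The resemblance to [11] lies in this common modulus; the tetrahedron equation itself is not needed.

The blocks are located with Dunkl operators, following [12], and with the Yangian symmetry of [5]. We prove what we need about both. The only substantial result quoted without proof is the irreducibility theorem for Yangian modules stated in Section 6.

## 2. The common-modulus lemma

The hypotheses below are the Dolan–Grady relations [13]. The conclusion is a self-adjoint form of Davies' description of finite-dimensional modules of the Onsager algebra [14]. We give a direct proof.

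**Lemma 4.** Let $n$ and $T=T_0+A+A^\dagger$ be self-adjoint operators on a finite-dimensional Hilbert space, with $[n,T_0]=0$ and $[n,A]=-2A$. Suppose that $n$ connects only eigenspaces of $T$ whose eigenvalues differ by $0$ or $\pm L$. Write $A=\sum_{\kappa\in\mathbb R}A_\kappa$ with $[T_0,A_\kappa]=-2\kappa A_\kappa$.

Then $A_\kappa=0$ unless $|\kappa|<L/2$. For $|\kappa|<L/2$ put $f_\kappa=A_\kappa/\sqrt{\gamma(\kappa)}$ and $h_\kappa=[f_\kappa^\dagger,f_\kappa]$. The triples $(f_\kappa^\dagger,h_\kappa,f_\kappa)$ are mutually commuting representations of $\mathfrak{sl}_2$, and
$$G:=[A^\dagger,A]=\sum_\kappa\gamma(\kappa)h_\kappa .$$

*Proof.* Write $X'=[T_0,X]$ and $B=A-A^\dagger$. Then $[T,n]=2B$ and $[T,B]=B'+2G$. The hypothesis gives $[T,[T,B]]=L^2B$. The components of this equation of $\operatorname{ad}n$-weight $-4$, $-2$ and $0$ are
$$[A,A']=0,\qquad A''+2[A,G]=L^2A,\qquad 3G'=0 .$$
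So $G$ commutes with $T_0$, and $A_\kappa$ has joint weight $-2(\kappa,\gamma(\kappa))$ under $(\operatorname{ad}T_0,\operatorname{ad}G)$.

The points $(\kappa,\gamma(\kappa))$ lie on a parabola. The sum of two distinct such points determines the unordered pair, and their difference determines the ordered pair. Separate the joint weights in
$$0=[A,A']=2\sum_{\kappa<\lambda}(\kappa-\lambda)[A_\kappa,A_\lambda],\qquad G=\sum_{\kappa,\lambda}[A_\kappa^\dagger,A_\lambda].$$
Since $G$ has weight zero, we get $[A_\kappa,A_\lambda]=[A_\kappa^\dagger,A_\lambda]=0$ for $\kappa\ne\lambda$.

Hence $G_\kappa=[A_\kappa^\dagger,A_\kappa]$ satisfies $[G_\kappa,A_\kappa]=-2\gamma(\kappa)A_\kappa$. Multiplying by $A_\kappa^\dagger$ and taking traces gives
$$\operatorname{Tr}G_\kappa^2=2\gamma(\kappa)\operatorname{Tr}A_\kappa A_\kappa^\dagger .$$
If $\gamma(\kappa)\le0$, then $G_\kappa=0$. In that case $A_\kappa$ is normal and nilpotent, hence zero. Otherwise rescaling gives $[h_\kappa,f_\kappa]=-2f_\kappa$. ∎

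From now on $n=N-2D$ is the number of singly occupied sites. In the plane-wave basis,
$$D=\frac1L\sum_{m_1+m_2\equiv m_3+m_4\ (\mathrm{mod}\ L)}c^\dagger_{m_1\uparrow}c_{m_3\uparrow}c^\dagger_{m_2\downarrow}c_{m_4\downarrow},\qquad m_i\in\Lambda .$$
Since $|m_1+m_2-m_3-m_4|<2L$, each term changes $T$ by $0$ or $\pm L$. A single hop changes $n$ by $0$ or $\pm2$. **So Lemma 4 applies to the 1/r Hubbard chain.** It remains to find which $\mathfrak{sl}_2$-modules occur.

## 3. Local form and symmetries

Write states as products of one symbol per site, applied to the vacuum:
$$\circ_j=1,\qquad \uparrow_j=c^\dagger_{j\uparrow},\qquad\downarrow_j=c^\dagger_{j\downarrow},\qquad\bullet_j=z_j\,c^\dagger_{j\uparrow}c^\dagger_{j\downarrow}.$$
Note the phase in $\bullet_j$. We use the following notation.

- $\alpha,\beta,\zeta$ are elements of the odd space $S=\operatorname{span}(\uparrow,\downarrow)$, called spins.
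- $a,b$ are elements of the even space $C=\operatorname{span}(\bullet,\circ)$.
- $\langle\,,\rangle$ denotes the alternating forms with $\langle\uparrow,\downarrow\rangle=\langle\bullet,\circ\rangle=1$.
- $p_j$ and $q_j=1-p_j$ project site $j$ onto $S$ and $C$.
- $P_{jk}$ exchanges the labels $j,k$ in a product of symbols.

Put $g_{jk}=1/(z_j-z_k)$ and $w_{jk}=\theta_{jk}-\frac12=-w_{kj}=-\bar w_{jk}$. Also put
$$\xi_{jk}=\uparrow_j\downarrow_k-\downarrow_j\uparrow_k=\xi_{kj},\qquad \eta_{jk}=\bullet_j\circ_k-\circ_j\bullet_k=-\eta_{kj}.$$
Evaluating the hopping on two sites gives
$$T_0=\sum_{j\ne k}\theta_{jk}\,p_jq_kP_{jk},\qquad A=\sum_{j<k}A_{jk},$$
$$A_{jk}\,\alpha_j\beta_k=\langle\alpha,\beta\rangle g_{jk}\eta_{jk},\qquad A_{jk}^\dagger\, a_jb_k=\langle a,b\rangle\bar g_{jk}\xi_{jk}.\tag{1}$$
The last two operators vanish on the other types of two-site states.

For distinct indices we have the elementary identities
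$$\theta_{jk}\theta_{kj}=|g_{jk}|^2,\qquad \bar g_{kl}g_{jl}=\theta_{kl}\theta_{lj}=\theta_{kj}(w_{kl}+w_{lj}),\tag{2}$$
$$\sum_{k\ne j}w_{jk}=0,\qquad\sum_{k\ne j}|g_{jk}|^2=\frac{L^2-1}{12}.\tag{3}$$
Because $S$ and $C$ are two-dimensional,
$$\langle\alpha,\beta\rangle\zeta+\langle\beta,\zeta\rangle\alpha+\langle\zeta,\alpha\rangle\beta=0,\qquad \eta_{12}a_3+\eta_{23}a_1+\eta_{31}a_2=0.\tag{4}$$

Let $x\in\mathfrak{sl}(S)$ and $y\in\mathfrak{sl}(C)$, each extended by zero to $S\oplus C$. By (1), $\sum_jx_j$ and $\sum_jy_j$ commute with $T_0$, $A$ and $A^\dagger$. Define
$$Y(x)=\sum_{j\ne k}x_j\big(w_{jk}+\tfrac12q_k\big)P_{jk},\qquad \widetilde Y(y)=\sum_{j\ne k}y_j\big(w_{jk}-\tfrac12p_k\big)P_{jk}.$$
The next lemma is the symmetry of [5] in our conventions.

**Lemma 5.** $Y(x)$ and $\widetilde Y(y)$ commute with $A$ and $A^\dagger$.

*Proof.* Write $Y(x)=\sum_{j<k}Y_{jk}$, where
$$Y_{jk}\,\alpha_ja_k=\theta_{kj}(x\alpha)_ka_j,\qquad Y_{jk}\,\alpha_j\beta_k=w_{jk}\big(\beta_j(x\alpha)_k-(x\beta)_j\alpha_k\big),\qquad Y_{jk}\,a_jb_k=0.$$
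The form $\{\alpha,\beta\}=\langle x\alpha,\beta\rangle$ is symmetric. Define $R_{jk}$ like $A_{jk}$, with $\{\,,\}$ in place of $\langle\,,\rangle$. Then
$$[Y_{jk},A_{jk}]=2w_{jk}R_{jk}.$$

Take any three sites and call them $1,2,3$. We claim that, summing over distinct pairs $e,e'\subset\{1,2,3\}$,
$$\sum_{e\ne e'}[Y_e,A_{e'}]=(w_{13}-w_{23})R_{12}+\text{cyclic permutations}.\tag{5}$$
Put $\nu=z_3g_{31}g_{32}=g_{12}(w_{23}-w_{13})$. Both sides of (5) kill states with fewer than two spins on these sites.

On $\alpha_1\beta_2a_3$, the left side is $-(A_{23}Y_{13}+A_{13}Y_{23})$. By (4) it gives
$$-\nu\{\alpha,\beta\}(\eta_{32}a_1-\eta_{31}a_2)=-\nu\{\alpha,\beta\}\eta_{12}a_3,$$
as required.

On $\alpha_1\beta_2\zeta_3$, it suffices by symmetry to compare the components with the remaining spin at site 3. The terms $Y_{23}A_{13}+Y_{13}A_{23}$ give
$$\nu\,\eta_{12}\big(\langle\alpha,\zeta\rangle x\beta+\langle\beta,\zeta\rangle x\alpha\big)_3 .$$
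The terms $-A_{12}(Y_{13}+Y_{23})$ give
$$g_{12}\eta_{12}\Big(w_{13}\big(\langle\beta,\zeta\rangle x\alpha+\{\beta,\zeta\}\alpha\big)-w_{23}\big(\langle\alpha,\zeta\rangle x\beta+\{\alpha,\zeta\}\beta\big)\Big)_3 .$$
Their sum is
$$g_{12}\eta_{12}\Big(w_{13}\big(\{\beta,\zeta\}\alpha-\langle\alpha,\zeta\rangle x\beta\big)-w_{23}\big(\{\alpha,\zeta\}\beta-\langle\beta,\zeta\rangle x\alpha\big)\Big)_3 .$$
By (4), both inner brackets equal $\{\alpha,\beta\}\zeta$. This proves (5).

The total coefficient of $R_{jk}$ in $[Y(x),A]$ is therefore $2w_{jk}+\sum_{l\ne j,k}(w_{jl}-w_{kl})$, which vanishes by (3). Since $Y(x)^\dagger=Y(x^\dagger)$, also $[Y(x),A^\dagger]=0$.

Finally, let $\tau_j$ be the odd involution $\uparrow\leftrightarrow\bullet$, $\downarrow\leftrightarrow\circ$ at site $j$. Let $\Theta$ be $\tau_1\cdots\tau_L$ followed by complex conjugation in the symbol basis. The $\tau_j$ anticommute, and $\tau_j\tau_k$ sends $\xi_{jk}\mapsto-\eta_{jk}$ and $\eta_{jk}\mapsto\xi_{jk}$. So conjugation by $\Theta$ sends
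$$p_j\mapsto q_j,\qquad P_{jk}\mapsto-P_{jk},\qquad A\mapsto-A^\dagger,\qquad Y(x)\mapsto\widetilde Y(\tau\bar x\tau).$$
This gives the statement for $\widetilde Y$. ∎

## 4. Diagonalising $T_0$

### Dunkl operators

Let $M$ be the $\ell^2$-space of the $L!$ orderings $(z_1,\dots,z_L)$ of the $L$-th roots of unity. The $z_j$ are now coordinate functions, and (2) and (3) hold pointwise. Let $K_{jk}$ exchange two coordinates. Define self-adjoint operators
$$d_j=\sum_{k\ne j}\big(w_{jk}+\tfrac12\operatorname{sgn}(k-j)\big)K_{jk},\qquad \Omega=\sum_{j\ne k}|g_{jk}|^2(1-K_{jk}).$$

Let $\mathbf m=(m_1,\dots,m_L)$ be an ordering of $\Lambda$. Call the edge $\kappa$ an *ascent* if $\kappa-\frac12$ precedes $\kappa+\frac12$ in $\mathbf m$. Let $s_i\mathbf m$ be $\mathbf m$ with entries $i$ and $i+1$ exchanged.

**Lemma 6.** $M$ has an orthonormal basis $v_{\mathbf m}$, indexed by the orderings of $\Lambda$, such that
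$$d_jv_{\mathbf m}=m_jv_{\mathbf m},\qquad \Omega v_{\mathbf m}=\sum_{\text{ascents }\kappa}\gamma(\kappa)\,v_{\mathbf m}.\tag{6}$$
Moreover, with $\delta=m_i-m_{i+1}$,
$$K_{i,i+1}v_{\mathbf m}=\delta^{-1}v_{\mathbf m}+t\,v_{s_i\mathbf m},\qquad |t|^2=1-\delta^{-2}.\tag{7}$$

*Proof.* By (3), the constant function satisfies (6) for the decreasing ordering. We generate the other eigenvectors by two moves.

*Exchange.* The operator $K=K_{i,i+1}$ commutes with $\Omega$ and with $d_l$ for $l\ne i,i+1$. It also satisfies $Kd_i-d_{i+1}K=1$. Suppose a unit vector $v$ satisfies (6) for $\mathbf m$. Then $(K-\delta^{-1})v$ has $d$-weight $s_i\mathbf m$. It is therefore orthogonal to $v$, and its squared norm is $1-\delta^{-2}$. If $|\delta|\ge2$, it is nonzero and the ascents are unchanged.

*Rotation.* Put $(\pi F)(z)=z_1F(z_2,\dots,z_L,z_1)$. From $z_1\theta_{k1}K_{1k}z_1^{-1}=-\theta_{1k}K_{1k}$ we get $\pi d_j\pi^{-1}=d_{j+1}$, with indices modulo $L$. From $[\Omega,z_1]=-2d_1z_1$ we get $\Omega\pi=\pi(\Omega-2d_L)$. So $\pi$ moves the last entry $m$ to the front and changes $\Omega$ by
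$$-2m=\gamma(m+\tfrac12)-\gamma(m-\tfrac12).$$
This is exactly the change in the ascent sum, including at the ends of $\Lambda$, because $\gamma(\pm L/2)=0$.

These reversible moves connect every ordering to the decreasing one. Indeed, regard the ordering as cyclic, and suppose the entries larger than $m$ already form a decreasing block. Slide that block to the right, past entries smaller than $m$, until it meets $m$. Then repeat with $m-1$.

We obtain $L!$ eigenvectors with distinct weights, hence an orthonormal basis. The exchange step gives (7). ∎

### Patterns

A *pattern* is a tiling of $\Lambda$ by monomers and dimers, with each tile coloured s or c. A *run* is a maximal interval of monomers of one colour.

Each word determines a pattern. Occurrences of $\uparrow\downarrow$ are s-dimers, occurrences of $\bullet\circ$ are c-dimers, and the other letters are monomers of colour s (for $\uparrow,\downarrow$) or c (for $\bullet,\circ$). Conversely, the words with a given pattern are obtained by filling s-runs with $\downarrow\cdots\downarrow\uparrow\cdots\uparrow$ and c-runs with $\circ\cdots\circ\bullet\cdots\bullet$. Hence
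$$\sum_{\text{patterns}}\ \prod_{\text{runs }I}(|I|+1)=4^L.\tag{8}$$

**Lemma 7.** There is an orthogonal decomposition $\mathcal F=\bigoplus_{\mathfrak p}\mathcal F_{\mathfrak p}$ over patterns. As a module for $\mathfrak{sl}(S)\oplus\mathfrak{sl}(C)$,
$$\mathcal F_{\mathfrak p}\cong\bigotimes_{\text{s-runs }I}\operatorname{Sym}^{|I|}S\ \otimes\bigotimes_{\text{c-runs }I}\operatorname{Sym}^{|I|}C .$$
On $\mathcal F_{\mathfrak p}$, the operator $n$ is the number of s-coloured points of $\Lambda$, and $T_0$ is their sum.

*Proof.* A vector of $\mathcal F$ is the value, at the standard ordering of the roots of unity, of a unique $\Psi\in M\otimes\mathcal F$ with $K_{jk}\Psi=P_{jk}\Psi$ for all $j,k$. The operators of Section 3 are invariant under relabelling of sites, so they act pointwise on $\Psi$.

In the sector with $n$ spins, $\Psi$ is determined by its component $\psi\in M\otimes S^{\otimes n}\otimes C^{\otimes(L-n)}$. This identifies the sector, unitarily up to scale, with the space of $\psi$ satisfying
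$$K_{jk}\psi=-\Pi_{jk}\psi\quad(j,k\le n),\qquad K_{jk}\psi=\Pi_{jk}\psi\quad(j,k>n).\tag{9}$$
Here $\Pi_{jk}$ is the ordinary flip of tensor factors. On this space,
$$T_0=\sum_{j\le n<k}\theta_{jk}K_{jk}=d_1+\dots+d_n .$$

Given $\mathbf m$, colour $m_1,\dots,m_n$ by s and the other points by c. *Mark* an edge in either of two cases: both ends are s and it is not an ascent, or both ends are c and it is an ascent. On an edge with differently coloured ends, the s end always comes first. So the colouring and the marks determine all ascents.

Group the orderings into classes with the same colouring and marks. By (7), each class spans an $S_n\times S_{L-n}$-invariant subspace of $M$. The solutions of (9) therefore split orthogonally over classes.

Fix a class and write $\psi=\sum v_{\mathbf m}\otimes\psi_{\mathbf m}$. For $i\ne n$, equations (7) and (9) give
$$\delta^{-1}\psi_{\mathbf m}+\bar t\,\psi_{s_i\mathbf m}=\mp\Pi_{i,i+1}\psi_{\mathbf m},\tag{10}$$
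with the upper sign for $i<n$. Within each colour, the orderings in the class are the linear extensions of a partial order. They are therefore connected by exchanges with $|\delta|\ge2$. Hence $\psi\mapsto\psi_{\mathbf m}$ is injective for any one $\mathbf m$ in the class.

If $|\delta|=1$, then $t=0$. In that case (10) says that $\psi_{\mathbf m}$ is antisymmetric in factors $i,i+1$ when the edge is marked, and symmetric when it is not.

Take any disjoint one-coloured intervals of $\Lambda$, each having all or none of its edges marked. We can choose $\mathbf m$ in the class so that each interval occupies consecutive positions. To do so, contract the intervals and take a linear extension of the resulting oriented path, with colour s first.

If two adjacent edges are marked, such a choice makes $\psi_{\mathbf m}$ antisymmetric in three two-dimensional factors, so $\psi=0$. Otherwise the marked edges are the dimers of a pattern $\mathfrak p$. Let $\mathcal F_{\mathfrak p}$ be the solution space of that class, and choose $\mathbf m$ with every dimer and every run consecutive. Then $\psi\mapsto\psi_{\mathbf m}$ embeds $\mathcal F_{\mathfrak p}$ equivariantly into a tensor product of singlets (one per dimer) and symmetric powers (one per run).

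Since $\dim\mathcal F=4^L$, equation (8) shows that every one of these embeddings is onto. ∎

## 5. Diagonalising $G$

**Lemma 8.** On $\mathcal F_{\mathfrak p}$,
$$G=\sum_{\text{s-dimers }\kappa}\gamma(\kappa)-\sum_{\text{c-dimers }\kappa}\gamma(\kappa).$$

*Proof.* On the sector with $n$ spins put $Q=d_1^2+\dots+d_n^2$. The operator $\Omega$ acts on $\mathcal F$ as $\sum_{j\ne k}|g_{jk}|^2(1-P_{jk})$. We shall prove
$$G=\frac{L^2-1}4\,n-T_0-Q-\Omega.\tag{11}$$
Summing over ordered triples of distinct sites, define
$$X=\sum_{j,k,l}\theta_{kl}\theta_{lj}\;p_kq_j\,\big(q_lP_{jk}P_{kl}-p_lP_{jk}P_{jl}\big).$$

*Step 1: $Q=\frac{L^2-1}{12}n+X$.* Write $d_j=\sum_kr_{jk}$, where $r_{jk}=-r_{kj}=\theta_{jk}K_{jk}$ for $j<k$. The squares $r_{jk}^2=|g_{jk}|^2$ give the first term, by (3).

For three indices, written $1<2<3$, put $Z=K_{12}K_{13}$. The cross terms in $d_1^2$, $d_2^2$ and $d_3^2$ are respectively
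$$\theta_{12}\theta_{23}Z+\text{h.c.},\qquad-\theta_{13}\theta_{23}Z+\text{h.c.},\qquad\theta_{21}\theta_{13}Z+\text{h.c.}$$
They sum to zero by (2). So the triple contributes the first expression to $Q$ if exactly one index is at most $n$. It contributes minus the third if exactly two are, and nothing otherwise.

On $\Psi$, the operator $Z$ acts as $P_{13}P_{12}=P_{23}P_{13}$. The two contributions are thus the terms of $X$ with $(j,k,l)=(3,1,2)$ and $(3,2,1)$. Their adjoints are the terms obtained by exchanging $2\leftrightarrow3$ and $1\leftrightarrow2$, respectively.

*Step 2: two-site terms of $G$.* By (1),
$$[A_{jk}^\dagger,A_{jk}]=2|g_{jk}|^2\big((1+P_{jk})p_jp_k-(1-P_{jk})q_jq_k\big).$$
The bracket equals $P_{jk}-1+p_j+p_k-(p_jq_k+q_jp_k)P_{jk}$. Summing over $j<k$ gives
$$-\Omega+\frac{L^2-1}6\,n-2\sum_{j\ne k}|g_{jk}|^2p_kq_jP_{jk}.\tag{12}$$

*Step 3: three-site terms of $G$.* By (1) and (2),
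$$-A_{jl}A_{kl}^\dagger\;\alpha_ja_kb_l=\theta_{kl}\theta_{lj}\,(\alpha_ka_jb_l-\alpha_ka_lb_j),$$
$$A_{kl}^\dagger A_{jl}\;\alpha_ja_k\beta_l=\theta_{kl}\theta_{lj}\,(\alpha_ka_j\beta_l+\alpha_la_j\beta_k).$$
Each of these products kills all other types of states. So the three-site terms sum to
$$\sum_{j,k,l}\theta_{kl}\theta_{lj}\,p_kq_jP_{jk}-X.$$
By (2) and (3),
$$\sum_{l\neq j,k}\theta_{kl}\theta_{lj}=-2w_{kj}\theta_{kj}=2|g_{jk}|^2-\theta_{kj}.$$
Adding (12) gives $G=-\Omega+\frac{L^2-1}6n-T_0-X$. With Step 1, this proves (11).

*Step 4: eigenvalues.* We have $\gamma(m+\frac12)=\frac{L^2-1}4-m-m^2$. So (6) and (11) give
$$G=\sum_\kappa\gamma(\kappa)\Big(\mathbf 1[\kappa-\tfrac12\text{ has colour s}]-\mathbf 1[\kappa\text{ is an ascent}]\Big).$$
The bracket is $1$ on s-dimers, $-1$ on c-dimers, and $0$ on all other edges. ∎

## 6. Proof of Theorem 1

### Monomers are conserved

We use the following standard theorem of Tarasov and of Chari and Pressley [15; 16, §12.1].

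> The Yangian of $\mathfrak{sl}_2$ is generated by elements $x$ and $\hat x$, for $x\in\mathfrak{sl}_2$. On a tensor product, $\hat x$ acts as $\hat x\otimes1+1\otimes\hat x+\frac12[x\otimes1,\mathcal C]$, where the Casimir tensor $\mathcal C$ equals $\Pi-\frac12$ on $\mathbb C^2\otimes\mathbb C^2$. For a string $I=\{m,m+1,\dots,m'\}$, let $V(I)=\operatorname{Sym}^{|I|}\mathbb C^2$ with $\hat x=\frac{m+m'}2x$. Suppose $I_1,\dots,I_r$ are disjoint strings and no union of two of them is a string. Then $V(I_1)\otimes\dots\otimes V(I_r)$ is irreducible. Such modules with different sets $I_1\cup\dots\cup I_r$ have different Drinfeld polynomials, so they are not isomorphic.

In the realisation (9), the operators of Lemma 5 become
$$Y(x)=\sum_{j\le n}x_jd_j+\frac12\sum_{j<k\le n}(x_j-x_k)\Pi_{jk},$$
$$\widetilde Y(y)=\sum_{j>n}y_jd_j-\frac12\sum_{n<j<k}(y_j-y_k)\Pi_{jk}.$$
They preserve each $\mathcal F_{\mathfrak p}$, and act on the component $\psi_{\mathbf m}$ with $d_j$ replaced by $m_j$. This is the tensor product action above, with the factors in reverse order in the case of $\widetilde Y$.

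Take $\mathbf m$ as at the end of the proof of Lemma 7. The terms internal to a dimer kill its singlet. On a run every $\Pi_{jk}$ equals $1$, and the internal terms give the centre of the run times $\sum x_j$, or times $\sum y_j$.

Thus, for the first Yangian, $\mathcal F_{\mathfrak p}$ is a sum of copies of $\bigotimes_{\text{s-runs}}V(I)$. For the second, it is a sum of copies of $\bigotimes_{\text{c-runs}}V(I)$. Distinct runs of one colour are never adjacent, so the quoted theorem applies.

By Lemma 5 and Schur's lemma, $A$ and $A^\dagger$ preserve both the set of s-monomers and the set of c-monomers.

### Every dimer is a spin one-half

Fix these two sets. The rest of $\Lambda$ has a unique dimer tiling $\mathcal D$. The corresponding subspace
$$\mathcal B=\bigoplus_{\mathcal E\subset\mathcal D}\mathcal F_{\mathcal E}$$
is invariant under $n$, $T_0$, $A$ and $A^\dagger$, hence under all $f_\kappa$ and $f_\kappa^\dagger$. Here $\mathcal E$ is the set of dimers coloured c. By Lemma 7, all the $\mathcal F_{\mathcal E}$ have the same dimension.

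By Lemmas 7 and 8, the joint eigenvalue of $(n,T_0,G)$ on $\mathcal F_{\mathcal E}$ is its value on $\mathcal F_\emptyset$ plus
$$-2\sum_{\kappa\in\mathcal E}\big(1,\kappa,\gamma(\kappa)\big).\tag{13}$$
By Lemma 4, $f_\kappa$ shifts this eigenvalue by $-2(1,\kappa,\gamma(\kappa))$.

The space $\mathcal F_\emptyset$ is the top eigenspace of $n$ in $\mathcal B$. It is therefore killed by every $f_\kappa^\dagger$ and preserved by every $h_\kappa$. Let $u\in\mathcal F_\emptyset$ be a joint eigenvector, with $h_\kappa u=\ell_\kappa u$. Each $\ell_\kappa$ is a nonnegative integer, and we now determine it.

1. If $\ell_\kappa\ge1$, then $f_\kappa u\ne0$. Comparing with (13) gives $\kappa\in\mathcal D$.
2. If $\ell_\kappa\ge2$, then $f_\kappa^2u\ne0$. By (13) there are distinct $\lambda,\lambda'\in\mathcal D$ with $\lambda+\lambda'=2\kappa$ and $\gamma(\lambda)+\gamma(\lambda')=2\gamma(\kappa)$. This contradicts the strict concavity of $\gamma$. So $\ell_\kappa\le1$.
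3. Computing $Gu$ by Lemmas 4 and 8 gives $\sum_{\kappa\in\mathcal D}\gamma(\kappa)\ell_\kappa=\sum_{\kappa\in\mathcal D}\gamma(\kappa)$. All these $\gamma(\kappa)$ are positive, so $\ell_\kappa=1$ for every $\kappa\in\mathcal D$.

Consequently, for $\mathcal E\subset\mathcal D$, the maps $\prod_{\kappa\in\mathcal E}f_\kappa$ are isometries on $\mathcal F_\emptyset$ with mutually orthogonal images. By dimension, the images fill $\mathcal B$. Hence
$$\mathcal B\cong\mathcal F_\emptyset\otimes(\mathbb C^2)^{\otimes\mathcal D},\qquad A=\sum_{\kappa\in\mathcal D}\sqrt{\gamma(\kappa)}\,f_\kappa ,$$
where $f_\kappa$ is the standard lowering operator of its factor.

By Lemma 7, $\mathcal F_\emptyset$ has an orthonormal weight basis labelled by the words of its pattern. Label the other basis vectors of $\mathcal B$ by letting $f_\kappa$ replace $\uparrow\downarrow$ at $\kappa$ with $\bullet\circ$. Then $T=T_0+A+A^\dagger$ has the stated form.

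The $f_\kappa$ commute with $\mathfrak{sl}(S)\oplus\mathfrak{sl}(C)$. So the labelling respects the differences $\#{\uparrow}-\#{\downarrow}$ and $\#{\bullet}-\#{\circ}$, as well as $n$. These three numbers determine $D$, $N_\uparrow$ and $N_\downarrow$. ∎

## 7. Consequences

Let $U\ge0$. On $[-W/2,W/2]$ the function $J$ is continuous, concave and nonnegative, with
$$J(-W/2)=0,\qquad J(W/2)=\max(W-U,0).$$
The lower dimer level $e(\varepsilon)=2\varepsilon-J(\varepsilon)$ is increasing and at most $U$.

Number the points of $\Lambda$ from $1$ to $L$, and let edge $j$ join points $j$ and $j+1$. For $0\le j\le L$ put $\varepsilon_j=W(j/L-\frac12)$ and $J_j=J(\varepsilon_j)$. The differences $\partial_j=J_j-J_{j-1}$ are nonincreasing.

### Ground-state energy

Let $N\le L$. Every energy level is a sum of tile energies. None of the following operations raises the energy or changes $N$:

- putting each dimer in its lower level;
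- moving all c-monomers to the right end;
- replacing one $\bullet$ monomer and one $\circ$ monomer by a dimer in its lower level.

Since $N\le L$, there are at least as many $\circ$ monomers as $\bullet$ monomers, so all the latter can be removed. Hence
$$E_0(N)=\Delta\sum_{j=1}^N\Big(j-\frac{L+1}2\Big)-M_N,\tag{14}$$
where $M_N$ is the largest weight of a matching of the path $1,\dots,N$ with edge weights $J_j$.

On any interval with an even number of points, the perfect matching is optimal. To see this, take another matching. Its edges outside the perfect matching form maximal progressions $b,b+2,\dots,b'$. Each progression excludes the perfect-matching edges $b-1,b+1,\dots,b'+1$, and different progressions exclude disjoint sets. Twice the weight gained by one progression is
$$\sum_{j=b,b+2,\dots,b'}(\partial_j-\partial_{j+1})-J_{b-1}-J_{b'+1}\ \le\ \partial_{b-1}-\partial_{b'+2}-J_{b-1}-J_{b'+1}.$$
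The right side equals $-J_{b-2}-J_{b'+2}\le0$, which proves the claim.

For even $N\le L$ we obtain
$$E_0(N)=\sum_{r=1}^{N/2}e(\varepsilon_{2r-1}).$$
This is a Riemann sum. As $N/L\to\rho\le1$,
$$\frac{E_0(N)}L\longrightarrow\frac{U\rho-W\rho(1-\rho)}4-\frac{(W+U)^3-\big((W+U)^2-4UW\rho\big)^{3/2}}{24\,UW},$$
with the value at $U=0$ understood as a limit.

### Proof of Corollary 3

Exchange the numbers of $\bullet$ and $\circ$ in each c-run. This matches the levels at $N=L-1$ with those at $N=L+1$ and adds $U$ to each. So $E_0(L+1)=E_0(L-1)+U$. By (14), the gap equals
$$U-\Delta(L-1)+2(M_L-M_{L-1}).$$

A matching of $1,\dots,L-1$ misses some odd point $2a+1$. On both sides of that point the perfect matching is optimal. Therefore
$$M_L-M_{L-1}=\min_{0\le a<L/2}\Big(J_{L-1}-\sum_{r=a+1}^{L/2-1}\partial_{2r}\Big).$$
Because $\partial_j$ is monotone, the sum equals $\frac12(J_{L-2}-J_{2a})+O(\max_j|\partial_j|)$, uniformly in $a$. The error tends to zero by uniform continuity of $J$. Also $\min_aJ_{2a}=J_0=0$.

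Hence $M_L-M_{L-1}\to\frac12J(W/2)$. The gap tends to $U-W+\max(W-U,0)=\max(U-W,0)$. ∎

### Commuting charges and ground states

By Theorem 1, the $L-1$ operators
$$(\Delta\kappa-\tfrac U2)\,h_\kappa+\Delta\sqrt{\gamma(\kappa)}\,(f_\kappa+f_\kappa^\dagger)$$
commute with each other and with $H$.

For even $N\le L$, the Fermi sea is the unique ground state at $U=0$. It therefore lies in the block with dimers on the edges $1,3,\dots,N-1$. A ground state at any $U\ge0$ is obtained by rotating each of these dimers:
$$\prod_\kappa\exp\Big(\tfrac12\big(\vartheta_\kappa(U)-\vartheta_\kappa(0)\big)(f_\kappa-f_\kappa^\dagger)\Big)\,|\text{Fermi sea}\rangle,$$
where $\vartheta_\kappa(U)=\arg\big(2\Delta\kappa-U+2i\Delta\sqrt{\gamma(\kappa)}\big)$.

### Free energy

Corollary 2 expresses $\operatorname{Tr}e^{-\beta(H-\mu N)}$ through a product of $4\times4$ transfer matrices. Their entries are positive and continuous in $\varepsilon$. The Perron eigenvalue $\lambda(\varepsilon)$ is the larger root of
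$$\lambda^2=\big(1+2e^{-\beta(\varepsilon-\mu)}+e^{-\beta(U-2\mu)}\big)\lambda+e^{2\beta\mu}\Big(e^{-2\beta\varepsilon}\big(e^{\beta J(\varepsilon)}-1\big)+e^{-\beta U}\big(e^{-\beta J(\varepsilon)}-1\big)\Big).$$
Cut the path into blocks of length about $\sqrt L$ and freeze $\varepsilon$ on each block. This changes every energy by $o(L)$. The Perron–Frobenius theorem then gives
$$\lim_{L\to\infty}\frac1L\log\operatorname{Tr}e^{-\beta(H-\mu N)}=\frac1W\int_{-W/2}^{W/2}\log\lambda(\varepsilon)\,d\varepsilon .$$
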